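\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,mathrsfs,fullpage,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{question}[thm]{Question}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\dd}{\mathscr{D}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cR}{\mathcal{R}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\Mod}{Mod}
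\DeclareMathOperator{\QCoh}{QCoh}
\DeclareMathOperator{\SkCat}{SkCat}
\DeclareMathOperator{\Dist}{Dist}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title{Projective generation for Hamiltonian quantizations\\ and skein categories}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Bellamy, Gunningham and Raskin proved that the category of equivariant $\dd$-modules for a reductive group acting on a smooth affine variety has a compact projective generator. We prove the same for any Hamiltonian action of a reductive group on a filtered quantization of an affine Poisson variety with finitely many symplectic leaves. In their original setting we give an explicit generator, described by a polytope which cannot be shrunk when the group is a torus. We also find an explicit compact projective generator for the skein category of a closed surface, for every connected reductive group and every $q$ that is not a root of unity. This proves the Categorical Finiteness Conjecture of Gunningham, Jordan and Vazirani. Each proof works by locating the smallest representation that occurs in a module.
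\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be a complex reductive group acting on an algebra $A$, with a quantum moment map $\nu\colon\g\to A$. We write $\Mod(A,G)$ for the category of strongly equivariant $A$-modules; the definitions are recalled in Section~\ref{sec:abelian}. When $A$ quantizes a Poisson variety $Y$, this category quantizes the stacky Hamiltonian reduction of $Y$ by $G$.

The basic example is the ring $A=\dd(X)$ of differential operators on a smooth affine $G$-variety. Here $Y=T^*X$ and $\Mod(A,G)=\QCoh(\dd_X,G)$. Bellamy, Gunningham and Raskin \cite[Theorem 1.4]{BGR} showed that this category has a compact projective generator. Their proof stratifies $X$ and glues generators in the equivariant derived category. In many cases of interest there is no variety $X$ to stratify:
\begin{itemize}
\item the Weyl algebra of a symplectic representation with no invariant Lagrangian subspace;
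\item central quotients of enveloping algebras and finite $W$-algebras of semisimple Lie algebras;
\item quantizations of conical symplectic singularities.
\end{itemize}
This suggests the following form of a question of Gunningham, Jordan and Vazirani \cite[Question 1.9]{GJV}.

\begin{question}\label{q:exist}
Which geometric conditions on $Y$ guarantee that $\Mod(A,G)$ has a compact projective generator?
\end{question}

\subsection{Induced modules}
Each finite dimensional representation $V\in\Rep(G)$ gives a compact projective object
\[
\cP_A(V)=A\otimes_{\cU\g}V
\]
of $\Mod(A,G)$, which we denote by $\cP_X(V)$ when $A=\dd(X)$. It is a generator exactly when every non-zero module has an irreducible $G$-submodule in common with $V$. So Question~\ref{q:exist} has a quantitative version, which for $\dd$-modules is raised in \cite[\S1.3]{BGR}.

\begin{question}\label{q:which}
Can one write down a representation $V$ for which $\cP_A(V)$ is a generator?
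\end{question}

\subsection{Main results}
Our answer to Question~\ref{q:exist} needs neither a polarization nor smoothness.

\begin{thm}\label{thm:main}
Let $G$ be a reductive group and $A$ a Hamiltonian quantization, in the sense of Definition~\ref{def:quant}, of an affine Poisson variety with finitely many symplectic leaves. Then $\cP_A(V)$ generates $\Mod(A,G)$ for some $V\in\Rep(G)$.
\end{thm}

The case $A=\dd(X)$ is \cite[Theorem 1.4]{BGR}. The theorem also covers twisted differential operators and the three families listed above; for the last of them, see \cite{Kal}.

\begin{remark}
The hypothesis on leaves cannot be dropped. If $G$ is connected and non-trivial and $A=\cU\g$, then $\Mod(A,G)$ is the category of all rational $G$-modules, which has no compact generator.
\end{remark}

The question in \cite{GJV} was prompted by a multiplicative analogue of $\Mod(A,G)$: modules over the skein category $\SkCat_G(\Sigma)$ of a closed surface. The \emph{Categorical Finiteness Conjecture} \cite[Conjecture 1.8]{GJV} predicts a compact projective generator when $q$ is generic. It is proved there for the two-torus with $G=GL_N$ or $SL_N$, and a proof by Detcherry and Jordan for $SL_2$ in every genus is announced in \cite[Remark 1.10]{GJV}. See also \cite[\S6.2]{Bai}. We prove the conjecture in general, with an explicit generator.

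Let $\Lambda^+$ be the set of dominant weights of $G$ and $\rho$ the half-sum of the positive roots. Let $\Dist_V$ be the module represented by one point of $\Sigma$ labelled by $V$.

\begin{thm}\label{thm:skein}
Let $G$ be connected reductive and let $\Sigma$ be a closed connected oriented surface of genus $g$. Assume that $q$ is not a root of unity. Then the set
\[
\mathsf S_g=\bigl\{\mu\in\Lambda^+ \ \big|\ (\omega,\mu-(2g-2)\rho)=0\text{ for all }\omega\in\Lambda^+\text{ with }\mu-2\omega\in\Lambda^+\bigr\}
\]
is finite, and $\bigoplus_{\mu\in\mathsf S_g}\Dist_{V_\mu}$ is a compact projective generator of the category of $\SkCat_G(\Sigma)$-modules. The cardinality of $\mathsf S_g$ is bounded independently of $g$. It is at most $3^r$ if the derived group of $G$ is simply connected of rank $r$.
\end{thm}

Theorem~\ref{thm:main} is proved in Sections~\ref{sec:traces} and~\ref{sec:fixed}. Theorem~\ref{thm:skein} is proved in Section~\ref{sec:skein}.

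\subsection{Computations}
For $\dd$-modules we can also answer Question~\ref{q:which}. Let $N$ be a representation of a reductive group $H$, possibly disconnected. Let $\beta_1,\dots,\beta_n$ be its weights for a maximal torus, listed with multiplicity. Call an irreducible $H$-module \emph{$N$-small} if all its weights lie in
\[
Z(N)=[0,\beta_1]+\dots+[0,\beta_n],
\]
the convex hull of the weights of $\bigwedge^\bullet N$. There are finitely many such modules.

If $x$ is a point with closed orbit in a smooth affine $G$-variety $X$, its \emph{slice} is the pair $(H,N)$ formed by its stabilizer and the normal space $T_xX/\g\cdot x$. Up to conjugacy there are finitely many slices \cite{Luna}.

\begin{thm}\label{thm:explicit}
Let $G$ be a reductive group.
\begin{enumerate}
\item[(i)] If $X$ is a representation of $G$ and $V$ is the sum of the $X$-small irreducible $G$-modules, then $\cP_X(V)$ generates $\QCoh(\dd_X,G)$.
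\item[(ii)] Let $X$ be any smooth affine $G$-variety. If $V|_H$ contains every $N$-small irreducible $H$-module for each slice $(H,N)$, then $\cP_X(V)$ generates $\QCoh(\dd_X,G)$.
\end{enumerate}
\end{thm}

Part (i) comes from Theorem~\ref{thm:weyl}, which treats all symplectic representations and all twists of the moment map. For a torus, no vertex of $Z(X)$ can be left out. Part (ii) follows by the slice argument of \cite[Theorem 1.8]{BGR}.

\subsection{Motivation}
The proofs draw on ideas from several sources.
\begin{itemize}
\item Minimal types, the shift by $2\rho$, and their detection in Lie algebra cohomology come from Vogan's work on Harish-Chandra modules \cite{Vogan}. Penkov and Zuckerman \cite{PZ} extended this method to arbitrary reductive pairs, so for central quotients of enveloping algebras Theorem~\ref{thm:main} is close to their results. For a general algebra $A$ we replace cohomology by traces. We compute these by Harish-Chandra's radial parts \cite{CM}; expansions of such traces over the Weyl group appear in \cite{EV}.
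\item The algebra $B$ of Section~\ref{sec:fixed} is familiar from category $\mathcal O$ \cite{BLPW}. The finiteness of its centre is in the spirit of \cite{ES} and of Losev's appendix to that paper.
\item The polytope in Theorem~\ref{thm:explicit} is an instance of the windows of \cite{SVdB,HLS}, and we use a Koszul complex much as those papers do. P\u adurariu and Toda \cite{PT} use the corresponding window for coherent sheaves on the cotangent stack as a proposed classical limit of $\dd$-modules. Projection onto a convex set and the word ``small'' are borrowed from \cite{SRV}. For tori, much finer information is in \cite{MVdB}.
\item Lemma~\ref{lem:braid} reflects the known fact that a surface braid group becomes a Heisenberg group when the half-twist is made central \cite{BGG,BPS}.
\end{itemize}

\subsection{Example: the Kauffman bracket}
For $G=SL_2$ and $g\geq1$ we have $\mathsf S_g=\{0,1,2g-2\}$. Three objects therefore generate in every genus: the empty set, a single strand, and the Jones--Wenzl projector on $2g-2$ strands. For $g=1$ this is the generator of \cite[Theorem 1.5]{GJV}.

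\subsection{Further questions}
We do not claim that our generators are minimal. For example, on the two-torus in type $A$ the generators of \cite{GJV} are in general smaller than ours. It would be interesting to know:
\begin{enumerate}
\item[-] which elements of $\mathsf S_g$ are really needed when $g\geq2$;
\item[-] whether $V$ can be described by a polytope in the full generality of Theorem~\ref{thm:main};
\item[-] whether Theorem~\ref{thm:skein} extends to other quasi-Hamiltonian reductions, as expected in \cite{GJV}.
\end{enumerate}

\section{Projective generators and minimal types}\label{sec:abelian}

We work over $\C$ until Section~\ref{sec:skein}.

\begin{defn}
A \emph{Hamiltonian $G$-algebra} is a unital algebra $A$ with a rational action of $G$ by automorphisms and an equivariant linear map $\nu\colon\g\to A$ such that $[\nu(x),a]=x\cdot a$ for $x\in\g$ and $a\in A$. An object of $\Mod(A,G)$ is an $A$-module $M$ with a rational $G$-action, such that $A\otimes M\to M$ is equivariant and the derivative of the $G$-action is given by $\nu$.
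\end{defn}

The map $\nu$ extends to an algebra homomorphism $\cU\g\to A$, also denoted $\nu$.

\begin{defn}\label{def:quant}
A \emph{Hamiltonian quantization} is a Hamiltonian $G$-algebra with an exhaustive $G$-stable algebra filtration $0=F_{-1}\subset F_0\subset F_1\subset\cdots$, such that $[F_i,F_j]\subset F_{i+j-d}$ for a fixed $d\geq1$ and $\gr A$ is finitely generated. The commutator induces a Poisson bracket of degree $-d$ on $\gr A$, and we say that $A$ quantizes $Y=(\Spec\gr A)_{\mathrm{red}}$.

The variety $Y$ has \emph{finitely many symplectic leaves} if it is a finite union of smooth locally closed subvarieties whose tangent spaces are spanned by the Hamiltonian vector fields.
\end{defn}

\begin{lem}\label{lem:gen}
Let $A$ be a Hamiltonian $G$-algebra.
\begin{enumerate}
\item[(i)] The object $\cP_A(V)$ is compact and projective. It is a generator if and only if $\Hom_G(V,M)\neq0$ for every non-zero $M\in\Mod(A,G)$.
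\item[(ii)] If $\cP_A(V)$ generates $\Mod(A,G^\circ)$, then $\cP_A(\Ind_{G^\circ}^GV)$ generates $\Mod(A,G)$.
\end{enumerate}
\end{lem}

\begin{proof}
The object $\cP_A(V)$ represents $\Hom_G(V,-)$, which is exact and preserves direct sums. An exact functor is faithful if and only if it kills no non-zero object. This gives (i), and (ii) follows by Frobenius reciprocity.
\end{proof}

For connected $G$ we fix a maximal torus $T$ and a triangular decomposition $\g=\fn^-\oplus\ft\oplus\fn$. Let $\Lambda$ be the character lattice of $T$ and $W$ the Weyl group, and put $w\cdot\mu=w(\mu+\rho)-\rho$. We fix a $W$-invariant inner product on $\Lambda_\R$ that is rational on $\Lambda$.

For $\eta\in\Lambda_\R$, define $H_\eta\in\ft$ by $m(H_\eta)=(\eta,m)$. We view elements of $\cU\ft$ as polynomial functions on $\Lambda$. The irreducible module of highest weight $\mu$ is $V_\mu$, and $M[m]$ is the $m$-weight space of $M$.

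A \emph{type} of a rational $G$-module $M$ is a weight $\mu\in\Lambda^+$ with $\Hom_G(V_\mu,M)\ne0$. It is \emph{minimal} if its length is least among the types of $M$. Every non-zero module has a minimal type.

\section{Traces at a minimal type}\label{sec:traces}

In this section $G$ is connected. We show that certain relations in $A$ impose equations on large minimal types.

\subsection{Background: radial parts}
Let $\K$ be the fraction field of $\C[\Lambda]=\bigoplus_m\C e^m$. The Lie algebra $\ft$ acts on $\K$ by derivations, so that $h(e^m)=h(m)e^m$ for $h\in\cU\ft$.

Given $\lambda\in\Lambda_\R$ and $f\in\C[\Lambda]$, let $\ord_\lambda f$ be the least value of $(\lambda,m)$ over the monomials $e^m$ occurring in $f$, with $\ord_\lambda0=\infty$. This extends to a valuation on $\K$. Let $\cR$ be the algebra of operators on $\K$ generated by $\ft$ and by multiplication by the functions $(e^\beta-1)^{-1}$, for $0\neq\beta\in\Lambda$.

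\begin{lem}\label{lem:tame}
Let $D\in\cR$.
\begin{enumerate}
\item[(i)] We have $\ord_\lambda Df\geq\ord_\lambda f$ for all $f\in\K$ and $\lambda\in\Lambda_\R$.
\item[(ii)] For every finite dimensional subspace $Q\subset\K$ there is a finite dimensional subspace $Q'\subset\K$ with $D(e^mQ)\subset e^mQ'$ for all $m\in\Lambda$.
\end{enumerate}
\end{lem}

\begin{proof}
Both properties are preserved by linear combinations and composites, so we check them on generators. For $H\in\ft$, part (i) is clear on $\C[\Lambda]$ and extends to $\K$ by the quotient rule. Part (ii) holds with $Q'=Q+HQ$. For multiplication by $(e^\beta-1)^{-1}$, part (ii) is clear, and part (i) holds because $\ord_\lambda(e^\beta-1)=\min\{0,(\lambda,\beta)\}\leq0$.
\end{proof}

For $V\in\Rep(G)$ and $u\in\End_\C(V)$, let $\Tr_V(u)\in\C[\Lambda]$ be the function $t\mapsto\operatorname{tr}(ut)$ on $T$. Thus $\Tr_V(1)=\ch V$, and $\Tr_V(hu)=h(\Tr_V(u))$ for $h\in\cU\ft$. If $f\colon V\to V'$ and $f'\colon V'\to V$ are linear maps of weights $-\gamma$ and $\gamma$, then
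\begin{equation}\label{eq:cyclic}
\Tr_V(f'f)=e^{\gamma}\,\Tr_{V'}(ff').
\end{equation}
Indeed, the trace of $f'f$ on $V[m]$ equals that of $ff'$ on $V'[m-\gamma]$.

\begin{lem}\label{lem:radial}
There is a linear map $\cU\g\to\cR$, $u\mapsto D_u$, such that $\Tr_V(u)=D_u(\ch V)$ for all $V\in\Rep(G)$.
\end{lem}

\begin{proof}
It suffices to find $D_u$ for $u$ in a spanning set, since we may then extend linearly from a basis. Take $u=hyx$ with $h\in\cU\ft$, $y\in\cU\fn^-[-\beta']$ and $x\in\cU\fn[\beta]$. We use induction on the height of $\beta$.

If $\beta\neq\beta'$, take $D_u=0$. If $\beta=\beta'=0$, then $u\in\cU\ft$ and we take $D_u=u$. Otherwise \eqref{eq:cyclic} gives $\Tr_V(xy)=e^\beta\Tr_V(yx)$, so
\[
\Tr_V(u)=h\bigl((e^\beta-1)^{-1}\Tr_V([x,y])\bigr).
\]
Writing $x$ and $y$ in terms of Chevalley generators shows that $[x,y]$ lies in the sum of the spaces $\cU\ft\cdot\cU\fn^-[-\beta'']\cdot\cU\fn[\beta'']$ with $\beta''<\beta$. The inductive hypothesis applies to it.
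\end{proof}

\begin{lem}\label{lem:lift}
For each $F\in\Rep(G)$ there is a finite dimensional subspace $\cU_F\subset\cU\g$ with the following property. For every $\mu\in\Lambda^+$, the image of every equivariant map $F\to\End_\C(V_\mu)$ is contained in the image of $\cU_F$.
\end{lem}

\begin{proof}
The map $\cU\g\to\End_\C(V_\mu)$ is surjective and equivariant, so every such map lifts to an element of $\Hom_G(F,\cU\g)$. By Hilbert's theorem, $\Hom_G(F,\Sym\g)$ is finitely generated over $(\Sym\g)^G$. Hence $\Hom_G(F,\cU\g)$ is finitely generated over the centre of $\cU\g$. The centre acts on $V_\mu$ by scalars, so we may take $\cU_F$ to be the sum of the images of a finite set of generators.
\end{proof}

\subsection{An equation for large minimal types}
For dominant $\lambda\in\Lambda_\R$, let $2\rho_\lambda$ be the sum of the roots $\alpha$ with $(\lambda,\alpha)>0$.

\begin{prop}\label{prop:key}
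Let $A$ be a Hamiltonian $G$-algebra and $\lambda\in\Lambda_\R$ a dominant unit vector. Suppose that $h\in\cU\ft$ satisfies
\begin{equation}\label{eq:relation}
\nu(h)=\sum_{i=1}^n a_i'a_i,\qquad a_i\in A[-\gamma_i],\quad a_i'\in A[\gamma_i],\quad(\lambda,\gamma_i)>0.
\end{equation}
Then there is $\epsilon>0$ with the following property. If $\mu$ is a minimal type of an object of $\Mod(A,G)$, with $|\mu|>\epsilon^{-1}$ and $\bigl|\mu/|\mu|-\lambda\bigr|<\epsilon$, then $h(\mu+2\rho_\lambda)=0$.
\end{prop}

\begin{proof}
We take the trace of \eqref{eq:relation} on $V_\mu$, isolate the terms of the Weyl character formula that point in the direction $\lambda$, and compare valuations. Fix a finite dimensional $G$-submodule $E\subset A$ containing all $a_i$ and $a_i'$. Our conditions on $\epsilon$ will depend only on $\lambda$, $E$ and \eqref{eq:relation}.

\emph{Step 1: the trace identity.}
Let $\mu$ be a minimal type of $M$. Choose a copy $V_\mu\subset M$ and an equivariant projection $\pi\colon M\to V_\mu$. Decompose $E\cdot V_\mu=\bigoplus_jV_{\mu_j}$, with projections $\pi_j$.

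Since $E\cdot V_\mu$ is a quotient of $E\otimes V_\mu$, each $\mu_j-\mu$ is a weight of $E$. For small $\epsilon$, every weight $\beta$ of $E$ with $(\lambda,\beta)<0$ satisfies $|\mu+\beta|<|\mu|$. Minimality of $\mu$ therefore gives
\begin{equation}\label{eq:up}
(\lambda,\mu_j)\geq(\lambda,\mu)\quad\text{for all }j.
\end{equation}

Put $f_{ij}=\pi_ja_i\colon V_\mu\to V_{\mu_j}$ and $f'_{ij}=\pi a_i'\colon V_{\mu_j}\to V_\mu$. Then $h$ acts on $V_\mu$ as $\sum_{i,j}f'_{ij}f_{ij}$. The composite $f_{ij}f'_{ij}$ is a value of the equivariant map
\[
E\otimes E\to\End_\C(V_{\mu_j}),\qquad a\otimes a'\mapsto\pi_j\,a\,\pi\,a'.
\]
By Lemma~\ref{lem:lift}, it is the action of some $u_{ij}\in\cU_{E\otimes E}$. Now \eqref{eq:cyclic} and Lemma~\ref{lem:radial} give
\begin{equation}\label{eq:trace}
h(\ch V_\mu)=\sum_{i,j}e^{\gamma_i}D_{u_{ij}}(\ch V_{\mu_j}).
\end{equation}

\emph{Step 2: separating the terms.}
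Let $\delta=\prod_{\alpha>0}(1-e^{-\alpha})$. By the Weyl character formula, \eqref{eq:trace} says that $\sum_{w\in W}(-1)^{\ell(w)}\tau_w=0$, where
\[
\tau_w=h(e^{w\cdot\mu}/\delta)-\sum_{i,j}e^{\gamma_i}D_{u_{ij}}(e^{w\cdot\mu_j}/\delta).
\]
The differences $w\cdot\mu-w\mu$ and $w\cdot\mu_j-w\mu$ lie in a fixed finite set. The operators $D_{u_{ij}}$ lie in a fixed finite dimensional subspace of $\cR$. By Lemma~\ref{lem:tame}(ii), there is a finite dimensional $Q\subset\K$, independent of $M$ and $\mu$, with $\tau_w\in e^{w\mu}Q$ for all $w$.

Choose a common denominator $p\in\C[\Lambda]$ for $Q$. Then every exponent occurring in $p\tau_w$ is within distance $C$ of $w\mu$, for a constant $C$ independent of $M$ and $\mu$.

Let $W_\lambda$ be the stabilizer of $\lambda$. For small $\epsilon$ we have $|w\mu-w'\mu|>2C$ whenever $w\in W_\lambda$ and $w'\notin W_\lambda$. In that case $p\tau_w$ and $p\tau_{w'}$ have no monomial in common. So the sum over $W_\lambda$ vanishes on its own:
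\begin{equation}\label{eq:partial}
h(\chi_\mu)=\sum_{i,j}e^{\gamma_i}D_{u_{ij}}(\chi_{\mu_j}),\qquad\text{where }\ \chi_\kappa=\delta^{-1}\sum_{w\in W_\lambda}(-1)^{\ell(w)}e^{w\cdot\kappa}.
\end{equation}

\emph{Step 3: valuations.}
For $\kappa\in\Lambda^+$, let $L_\kappa$ be the irreducible module of highest weight $\kappa$ for the Levi subgroup whose roots are those orthogonal to $\lambda$. The Weyl character formula for this subgroup gives
\[
\chi_\kappa=\frac{\ch L_\kappa}{\prod_{(\lambda,\alpha)>0}(1-e^{-\alpha})}
=\pm\frac{e^{2\rho_\lambda}\ch L_\kappa}{\prod_{(\lambda,\alpha)>0}(1-e^{\alpha})}.
\]
Every monomial of $e^{2\rho_\lambda}\ch L_\kappa$ has valuation $(\lambda,\kappa+2\rho_\lambda)$. Moreover $\chi_\kappa$ differs from $\pm e^{2\rho_\lambda}\ch L_\kappa$ by an element of strictly larger valuation.

By Lemma~\ref{lem:tame}(i), \eqref{eq:up} and the inequalities $(\lambda,\gamma_i)>0$, the right side of \eqref{eq:partial} has valuation greater than $(\lambda,\mu+2\rho_\lambda)$. Hence so does $h(e^{2\rho_\lambda}\ch L_\mu)$. But every monomial of this Laurent polynomial has valuation exactly $(\lambda,\mu+2\rho_\lambda)$, so it is zero. Its coefficient of $e^{\mu+2\rho_\lambda}$ is $h(\mu+2\rho_\lambda)$.
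\end{proof}

\section{Reduction to the fixed locus}\label{sec:fixed}

We now produce relations of the form \eqref{eq:relation}. In this section $G$ is connected, and $A$ is a Hamiltonian quantization of a variety $Y$ with finitely many symplectic leaves.

\subsection{The centre of the Cartan subquotient}
Let $\eta\in\Lambda$ satisfy $(\eta,\Lambda)\subset\Z$. It defines a one-parameter subgroup of $T$ and a grading $A_i=\bigoplus_{(\eta,m)=i}A[m]$. Consider the algebra
\[
B=A_0\Big/\sum_{i>0}A_iA_{-i}.
\]

\begin{lem}\label{lem:poisson}
Let $S$ be a finitely generated commutative Poisson algebra. Suppose that, for every prime Poisson ideal $\fp$, the fraction field of $S/\fp$ has Poisson centre $\C$. Then the Poisson centre of $S$ is finite dimensional.
\end{lem}

\begin{proof}
By Noetherian induction we may assume that $S\neq0$ and that the conclusion holds for $S/I$ whenever $I$ is a non-zero Poisson ideal. Let $\fp$ be maximal among the associated primes of $S$. In a Noetherian $\Q$-algebra, associated primes are stable under all derivations \cite{Sei}. So $\fp$ and its annihilator $I\neq0$ are Poisson ideals. By maximality of $\fp$, the $S/\fp$-module $I$ is torsion-free.

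Let $K$ be the fraction field of $S/\fp$. The derivations $\{s,-\}$ extend to the finite dimensional $K$-vector space $K\otimes_{S/\fp}I$, which contains $I$. We claim that Poisson central elements of $I$ that are independent over $\C$ remain independent over $K$. If not, take a shortest relation $\sum c_iz_i=0$, with $c_1=1$. Applying $\{s,-\}$ gives a shorter relation, so $\{s,c_i\}=0$ for all $s$ and $i$. Thus all $c_i$ lie in $\C$, a contradiction.

The Poisson centre of $S$ therefore meets $I$ in a finite dimensional space. Its image in $S/I$ is finite dimensional by induction.
\end{proof}

\begin{prop}\label{prop:b}
The centre of $B$ is finite dimensional. In particular, there is a non-zero polynomial $b$ with $b(\nu(H_\eta))\in\sum_{i>0}A_iA_{-i}$.
\end{prop}

\begin{proof}
Let $R=\gr A$, and let $R=\bigoplus_iR_i$ be the grading defined by $\eta$. Give $B$ the induced filtration. Then $S=\gr B$ is a Poisson quotient of
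\[
R_0\Big/\sum_{i>0}R_iR_{-i}=R/(R_i: i\neq0),
\]
the ring of functions on the fixed subscheme of $\eta$. Symbols of central elements of $B$ are Poisson central in $S$. So it suffices to check the hypothesis of Lemma~\ref{lem:poisson}.

A prime Poisson ideal of $S$ defines an irreducible closed subvariety $Y'\subset Y$. It is fixed pointwise by $\eta$, and the Hamiltonian vector fields $\xi_f$ with $f\in R_0$ are tangent to it. Since there are finitely many leaves, one of them contains a dense smooth open subset of $Y'$.

At a point $y$ of this subset, $T_yY'$ lies in the image of the map $R\to T_yY$, $f\mapsto\xi_f(y)$. This map is $\eta$-equivariant and $\eta$ acts trivially on $T_yY'$. Hence $T_yY'$ lies in the image of $R_0$. A rational function on $Y'$ killed by all $\xi_f$ with $f\in R_0$ thus has zero differential, and is constant.

The last statement follows because $\nu(H_\eta)$ is a central element of $A_0$.
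\end{proof}

\subsection{The proof of Theorem \ref{thm:main}}
By Lemma~\ref{lem:gen}, we may take $G$ connected, and it suffices to show that only finitely many weights occur as minimal types of objects of $\Mod(A,G)$. Suppose otherwise. Then there are minimal types $\mu_1,\mu_2,\dots$ such that $|\mu_k|\to\infty$ and $\mu_k/|\mu_k|$ converges to a dominant unit vector $\lambda$.

Choose weight vectors $x_1,\dots,x_n\in A$, of weights $\beta_1,\dots,\beta_n$, whose symbols generate $\gr A$. Number them so that those with $(\lambda,\beta_i)<0$ come last.

Consider the vectors $\eta\in\Lambda_\R$ such that $(\eta,\lambda)>0$ and each $(\eta,\beta_i)$ has the same sign ($+$, $0$ or $-$) as $(\lambda,\beta_i)$. They form a non-empty open cone in a rational subspace. So we can choose such an $\eta$ in $\Lambda$, with $(\eta,\Lambda)\subset\Z$. Let $b$ be the polynomial given by Proposition~\ref{prop:b}.

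The ordered monomials $x_1^{k_1}\cdots x_n^{k_n}$ span $A$. A monomial of negative degree for $\eta$ must end in a generator with $(\lambda,\beta_i)<0$. Therefore
\[
b(\nu(H_\eta))=\sum_{(\lambda,\beta_i)<0}a_i'x_i
\]
for some $a'_i\in A$. Projecting to $T$-weight zero, we may assume that $a_i'\in A[-\beta_i]$.

This is a relation of the form \eqref{eq:relation}, with $h=b(H_\eta)$. By Proposition~\ref{prop:key}, the number $(\eta,\mu_k+2\rho_\lambda)$ is a root of $b$ for all large $k$. These numbers tend to infinity, since $(\eta,\lambda)>0$. This contradicts $b\neq0$. \qed

\section{The linear case}\label{sec:linear}

This section is independent of Sections~\ref{sec:traces} and~\ref{sec:fixed}.

\subsection{Weyl algebras}
Let $G$ be connected and let $Y$ be a symplectic representation of $G$. Its Weyl algebra $A_Y$ is generated by $Y$, with commutators given by the symplectic form. There is a unique quantum moment map $\nu_0$ with values in the span of the elements $yy'+y'y$, for $y,y'\in Y$. Any other has the form $\nu=\nu_0+\chi$ with $\chi\in(\g^*)^G$.

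We fix $\chi$ and regard it as a $W$-invariant element of $\Lambda\otimes\C$. Put
\[
Z=\re\chi+\sum_{\beta}\,[0,\beta/2]\subset\Lambda_\R,
\]
where $\beta$ runs over the weights of $Y$ with multiplicity.

\begin{thm}\label{thm:weyl}
Every non-zero $M\in\Mod(A_Y,G)$ contains an irreducible $G$-module all of whose weights lie in $Z$.
\end{thm}

\begin{proof}
Write $h_Z(\xi)=\max_{z\in Z}(\xi,z)$, and consider the $W$-invariant polytope $\Delta=Z+\conv(W\rho)$. Choose a type $\mu$ of $M$ for which the distance from $\mu+\rho$ to $\Delta$ is least.

It suffices to show that $\mu+\rho\in\Delta$. Indeed, this gives $(\xi,\mu)\leq h_Z(\xi)$ for all dominant $\xi$. Every weight $m$ of $V_\mu$ then satisfies $(w\xi,m)\leq(\xi,\mu)\leq h_Z(w\xi)$ for all $w\in W$, so $m\in Z$.

Recall that $p\in\Delta$ is the point of $\Delta$ nearest to $x$ if and only if $p$ maximizes $(x-p,-)$ on $\Delta$. Let $p$ be the point nearest to $\mu+\rho$, and put $\lambda=\mu+\rho-p$. We must show that $\lambda=0$.

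First, $\lambda$ is dominant. For suppose that $(\lambda,\alpha)<0$ for a positive root $\alpha$. The inequality $(\lambda,s_\alpha p-p)\leq0$ gives $(p,\alpha)\leq0$. Then $(\mu+\rho,\alpha)<0$, which is false. It follows that
\begin{equation}\label{eq:support}
(\lambda,p)=h_Z(\lambda)+(\lambda,\rho).
\end{equation}

\emph{Step 1: a Koszul complex.}
Let $Y^+$ and $Y^-$ be the sums of the weight spaces of $Y$ on which $(\lambda,-)$ is positive and negative respectively. They are isotropic and dual to each other. Choose a basis $x_1,\dots,x_r$ of $Y^+$, of weights $\beta_1,\dots,\beta_r$. Let $y_1,\dots,y_r$ be the basis of $Y^-$ with $[y_i,x_j]=\delta_{ij}$. Then
\[
\nu(H_\lambda)=\sum_i(\lambda,\beta_i)\,x_iy_i+c,\qquad c=(\lambda,\chi)+\tfrac12\sum_i(\lambda,\beta_i),
\]
and $\re c=h_Z(\lambda)$.

Let $\theta_i\in(Y^-)^*$ be the basis dual to the $y_i$, so that $\theta_i$ has weight $\beta_i$. Consider the complex
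\[
K=M\otimes{\textstyle\bigwedge^\bullet}(Y^-)^*,\qquad d=\sum_iy_i\otimes\theta_i.
\]
As $\lambda$ is dominant, $Y^-$ is stable under the negative Borel subgroup $B^-$. So $K$ is a complex of $B^-$-modules. Let $\iota_i$ be contraction with $y_i$, and put $s=\sum_i(\lambda,\beta_i)\,x_i\otimes\iota_i$. Then
\[
ds+sd=\sum_i(\lambda,\beta_i)\,(x_iy_i\otimes1+1\otimes\theta_i\iota_i)=H_\lambda-c.
\]
Hence every weight $m$ of $H^\bullet(K)$ satisfies $(\lambda,m)=c$, and so $(\lambda,m)=h_Z(\lambda)$.

Let $C$ be the total complex of the Chevalley--Eilenberg double complex $\Hom(\bigwedge^\bullet\fn^-,K)$. A weight $m$ of $H^\bullet(C)$ is a weight of $H^\bullet(K)$ plus a sum of distinct positive roots. Therefore
\begin{equation}\label{eq:bound}
(\lambda,m)\leq h_Z(\lambda)+(\lambda,2\rho).
\end{equation}

\emph{Step 2: the weight $\mu+2\rho$ occurs in $H^\bullet(C)$.}
Refine the filtration of $\bigwedge^\bullet(Y^-)^*$ by the submodules $\bigwedge^{\geq j}(Y^-)^*$ to a $B^-$-stable filtration with one-dimensional quotients. The quotients have weights $\beta_I=\sum_{i\in I}\beta_i$, for $I\subset\{1,\dots,r\}$, and $d$ vanishes on the associated graded of $K$. We get a $T$-equivariant spectral sequence converging to $H^\bullet(C)$, with first page
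\[
\bigoplus_IH^{\bullet-|I|}(\fn^-,M)\otimes\C_{\beta_I}.
\]
By Kostant's theorem \cite{Kos}, $H^\bullet(\fn^-,V_{\mu'})$ is a sum of lines indexed by $w\in W$, of weight $w(\mu'+\rho)+\rho$ and degree $\dim\fn-\ell(w)$. So the weight $\mu+2\rho$ arises on the first page from the solutions of
\[
w(\mu'+\rho)=\mu+\rho-\beta_I,\qquad\mu'\text{ a type of }M.
\]

We claim that $I$ must be empty. Write $p=z+p'$, with $p'\in\conv(W\rho)$ and $z=\re\chi+\sum_\beta t_\beta\beta$, where $0\leq t_\beta\leq\frac12$. The point $z$ maximizes $(\lambda,-)$ on $Z$. So the coefficient of each $\beta_i$ is $\frac12$ and that of each $-\beta_i$ is $0$. Exchanging these two coefficients for $i\in I$ shows that $p-\beta_I\in\Delta$.

Now $(\mu+\rho-\beta_I)-(p-\beta_I)=\lambda$. If $I\neq\emptyset$, then $p-\beta_I$ does not maximize $(\lambda,-)$ on $\Delta$, so it is not the point nearest to $\mu+\rho-\beta_I$. Hence the distance from $\mu+\rho-\beta_I$ to $\Delta$ is less than $|\lambda|$. By $W$-invariance the same holds for $\mu'+\rho$, contrary to the choice of $\mu$.

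So $I=\emptyset$, which forces $w=1$ and $\mu'=\mu$. The $(\mu+2\rho)$-weight space of the first page is thus non-zero and concentrated in the single degree $\dim\fn$. It therefore survives to $H^\bullet(C)$.

\emph{Step 3.}
By \eqref{eq:bound} we now have $(\lambda,\mu)\leq h_Z(\lambda)$. Together with \eqref{eq:support}, this gives $|\lambda|^2=(\lambda,\mu+\rho-p)\leq0$.
\end{proof}

\subsection{The proof of Theorem \ref{thm:explicit}}
Let $X$ be a representation with weights $\beta_1,\dots,\beta_n$ and corresponding coordinates $z_1,\dots,z_n$. Then $\dd(X)=A_Y$ for $Y=X\oplus X^*$. For $H\in\ft$ we have
\[
\nu(H)=-\sum_i\beta_i(H)\,z_i\partial_i=\nu_0(H)+\tfrac12\sum_i\beta_i(H).
\]
Hence $Z=\frac12\sum_i\beta_i+\sum_i[-\beta_i/2,\beta_i/2]=Z(X)$.

By Theorem~\ref{thm:weyl}, a non-zero $M\in\QCoh(\dd_X,G)$ contains an irreducible $G^\circ$-module $L$ with weights in $Z(X)$. We have $G=G^\circ N_G(T)$, and $N_G(T)$ preserves $Z(X)$. So the $G$-module generated by $L$ also has its weights in $Z(X)$, and its irreducible summands are $X$-small. This proves (i).

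For (ii) we use Luna's slice theorem \cite{Luna}, in the following form. Let $x\in X$ have closed orbit and slice $(H,N)$. There is a smooth affine $H$-stable locally closed subvariety $S\ni x$ with an $H$-equivariant \'etale map $S\to N$, such that $\varphi\colon G\times_HS\to X$ is \'etale and
\[
\C[G\times_HS]=\C[S]^H\otimes_{\C[X]^G}\C[X].
\]
The images of the maps $\varphi$ are open and $G$-stable, and their union contains every closed orbit. So they cover $X$. Given a non-zero $M\in\QCoh(\dd_X,G)$, we can therefore choose $x$ with $\varphi^*M\neq0$.

The restriction $M_S=\C[S]\otimes_{\C[X]}M$ is an $H$-equivariant $\dd_S$-module. It is non-zero because $\varphi^*M=\Ind_H^GM_S$. The \'etale map $S\to N$ gives an equivariant homomorphism $\dd(N)\to\dd(S)$ compatible with the moment maps. Thus $M_S$ is a non-zero object of $\QCoh(\dd_N,H)$. By (i) and the hypothesis on $V$,
\[
0\neq\Hom_H(V,M_S)=\Hom_G(V,\varphi^*M)=\C[S]^H\otimes_{\C[X]^G}\Hom_G(V,M).
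\]
Hence $\Hom_G(V,M)\neq0$. \qed

\subsection*{Example}
Let $G$ be a torus acting linearly on $X$, and let $p$ be a vertex of $Z(X)$. Choose $\lambda$ such that $p$ is the only point of $Z(X)$ maximizing $(\lambda,-)$. Split $X=X_{>0}\oplus X_{\leq0}$ according to the sign of $(\lambda,-)$. The module of delta functions along $X_{\leq0}$ is equivariant, and as a $G$-module it is
\[
\det X_{>0}\otimes\Sym X_{>0}\otimes\Sym X_{\leq0}^*.
\]
The line $\det X_{>0}$ has weight $p$, and every weight $m\neq p$ of this module has $(\lambda,m)>(\lambda,p)$. So $p$ is its only weight in $Z(X)$. Consequently Theorem~\ref{thm:explicit}(i) becomes false if $Z(X)$ is replaced by any proper convex subset.

For $\C^\times$ acting on $\mathbb A^1$ with weight $a\neq0$, the theorem gives $|a|+1$ characters. This is exactly the number of indecomposable projectives found in \cite[\S6]{BGR}.

\section{Projective generators for the skein category of a closed surface}\label{sec:skein}

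\subsection{Background: skein categories}
Let $G$ be connected, with the inner product on $\Lambda_\R$ normalized on the roots as usual. Let $k$ be a field of characteristic zero and let $q\in k^\times$ not be a root of unity. We fix a root of $q$ in $k$ so that $q^{(\omega,\omega')}$ is defined for all $\omega,\omega'\in\Lambda$. We use these standard facts about the ribbon category $\Rep_q(G)$; see \cite{CP,Jan}.
\begin{itemize}
\item It is semisimple, with absolutely simple objects $V_\mu$ for $\mu\in\Lambda^+$.
\item The product $V_\omega\otimes V_{\omega'}$ contains $V_{\omega+\omega'}$ once; we call this the top summand. All other summands have highest weights that are lower in the dominance order, and hence shorter.
\item The double braiding acts on the top summand by $q^{2(\omega,\omega')}$. If $\omega=\omega'$, the braiding acts on it by $q^{(\omega,\omega)}$.
\item The twist on $V_\omega$ is $\pm q^{(\omega,\omega+2\rho)}$, where the sign depends on the choice of ribbon element.
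\end{itemize}

An object of $\SkCat_G(\Sigma)$ is a finite set of framed points of $\Sigma$ labelled by objects of $\Rep_q(G)$. Morphisms are linear combinations of coloured ribbon graphs in $\Sigma\times[0,1]$, up to isotopy and the relations that hold in a ball \cite[\S2]{GJV}.

A disc $\mathbb D\subset\Sigma$ gives a linear functor $V\mapsto\Dist_V$ from $\Rep_q(G)$ to $\SkCat_G(\Sigma)$. A row of labelled points in $\mathbb D$ is identified with the image of the tensor product of the labels. Since $\Sigma$ is connected, every object is isomorphic to some $\Dist_V$.

A \emph{module} is a linear functor $\cM$ from $\SkCat_G(\Sigma)^{\mathrm{op}}$ to vector spaces. By Yoneda's lemma, the module represented by $\Dist_V$ is compact and projective, and its maps to $\cM$ are given by $\cM(\Dist_V)$. We call $\mu$ a \emph{type} of $\cM$ if $\cM(\Dist_{V_\mu})\neq0$. Every non-zero module has a type of least length, which we again call \emph{minimal}.

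\subsection{Braids on two strands}
Choose closed round discs $D_0\subset D_1\subset\mathbb D$. Choose horizontally framed points $p_1\in\mathbb D\smallsetminus D_1$, $p_2\in D_1\smallsetminus D_0$ and $p_3\in D_0$, lying in this order on a horizontal line. Put $\Sigma^\circ=\Sigma\smallsetminus D_0$.

Let $\mathsf B$ be the group of two-strand braids in $\Sigma^\circ$ based at $\{p_1,p_2\}$, and $\mathsf{FB}$ the corresponding group of framed braids. We need three elements of $\mathsf{FB}$:
\begin{itemize}
\item the half-twist $\sigma$ exchanging $p_1$ and $p_2$ near the segment $[p_1,p_2]$, with horizontal framing;
\item the braid $\partial$ in which $p_1$ travels once around $D_1$ inside $\mathbb D$, with horizontal framing;
\item the full twist $t$ of the framing at $p_1$.
\end{itemize}
All three turn counterclockwise, which we take to be the positive direction for crossings and twists. The opposite convention inverts all the scalars below and leads to the same conclusion.

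\begin{lem}\label{lem:braid}
There is an integer $a$, depending only on $\Sigma$, with the following property. If $\mathsf{FB}$ acts linearly on a vector space, and $\sigma$ and $t$ act by scalars $s$ and $\theta$, then $\partial$ acts by $s^a\theta^{2g-2}$.
\end{lem}

\begin{proof}
We first show that the image of $\partial$ in $\mathsf B$ lies in the normal closure of $\sigma$. A loop in $\Gamma=\pi_1(\Sigma\smallsetminus D_1,p_1)$ gives a pure braid in which $p_2$ stays fixed. The boundary loop $\partial$ lies in $[\Gamma,\Gamma]$. So it suffices to show that any $\gamma,\gamma'\in\Gamma$ commute modulo the normal closure of $\sigma$.

The braid $\gamma$ becomes trivial when we forget the first strand, and $\sigma\gamma'\sigma^{-1}$ becomes trivial when we forget the second. Their commutator $c$ therefore becomes trivial when we forget either strand. Forgetting the first point is a fibration from the ordered configuration space to $\Sigma^\circ$, with fibre $\Sigma^\circ\smallsetminus\{p_2\}$. By its homotopy exact sequence, $c$ comes from an element of
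\[
\ker\bigl(\pi_1(\Sigma^\circ\smallsetminus\{p_2\},p_1)\to\pi_1(\Sigma^\circ,p_1)\bigr).
\]
This kernel is normally generated by a loop around $p_2$, which gives the braid $\sigma^2$. So $c$ lies in the normal closure of $\sigma$. Modulo that subgroup, $c=[\gamma,\gamma']$, as required.

Write the image of $\partial$ in $\mathsf B$ as a product of conjugates of $\sigma^{\pm1}$, and let $a$ be the sum of the exponents. Choose a nowhere vanishing vector field $\xi$ on $\Sigma^\circ$ that equals the horizontal field near $[p_1,p_2]$. Framing every strand by $\xi$ defines a homomorphism $\mathsf B\to\mathsf{FB}$ which sends $\sigma$ to $\sigma$. Hence the $\xi$-framed version $\partial_\xi$ of $\partial$ acts by $s^a$.

By the Poincar\'e--Hopf theorem, $\xi$ makes $2-2g$ counterclockwise turns relative to the horizontal field along a counterclockwise loop around $D_0$. Thus $\partial_\xi=\partial\,t^{2-2g}$, and the lemma follows.
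\end{proof}

\begin{prop}\label{prop:skein}
Let $\mu$ be a minimal type of a $\SkCat_G(\Sigma)$-module $\cM$. If $\omega$ and $\mu-2\omega$ lie in $\Lambda^+$, then $(\omega,\mu-(2g-2)\rho)=0$.
\end{prop}

\begin{proof}
Label $p_1$ and $p_2$ by $V_\omega$, and $p_3$ by $V_{\mu-2\omega}$. This gives the object $\Dist_V$ with $V=V_\omega\otimes V_\omega\otimes V_{\mu-2\omega}$. Adding a vertical strand at $p_3$, the group $\mathsf{FB}$ acts on $\Dist_V$, and hence on $\cM(\Dist_V)$.

The top summand of $V$ is $V_\mu$, and all other summands have shorter highest weights. By minimality,
\[
\cM(\Dist_V)=\cM(\Dist_{V_\mu})\neq0.
\]
An endomorphism of $V$ therefore acts on this space by the scalar by which it acts on $V_\mu$.

The braids $\sigma$, $t$ and $\partial$ lie over $\mathbb D$, so they come from endomorphisms of $V$. These are the braiding of the first two factors, the twist of the first factor, and the double braiding of the first factor with the other two. Their scalars are
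\[
q^{(\omega,\omega)},\qquad\pm q^{(\omega,\omega+2\rho)},\qquad q^{2(\omega,\mu-\omega)}.
\]
Since $2g-2$ is even and $q$ is not a root of unity, Lemma~\ref{lem:braid} gives
\begin{equation}\label{eq:exponents}
2(\omega,\mu-\omega)=a\,(\omega,\omega)+(2g-2)(\omega,\omega+2\rho).
\end{equation}

The integer $a$ does not depend on $G$ or $\cM$, so one example determines it. Take $G=GL_1$, so that $\Lambda^+=\Z$ and $\rho=0$, and let $\cM$ be represented by the empty object. The empty skein is non-zero: after embedding $\Sigma\times[0,1]$ in $\R^3$, its Reshetikhin--Turaev evaluation is $1$. So $\mu=0$ is a minimal type. With $\omega=1$, equation \eqref{eq:exponents} gives $-2=a+2g-2$. Hence $a=-2g$.

Substituting this value in \eqref{eq:exponents} for general $G$, the terms in $(\omega,\omega)$ cancel. We are left with $(\omega,\mu)=(2g-2)(\omega,\rho)$.
\end{proof}

\subsection{The proof of Theorem \ref{thm:skein}}
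By Proposition~\ref{prop:skein}, every non-zero module has a type in $\mathsf S_g$. So the projective module $\bigoplus_{\mu\in\mathsf S_g}\Dist_{V_\mu}$ is a generator. It remains to bound $|\mathsf S_g|$.

Let $\alpha_1,\dots,\alpha_r$ be the simple roots. Choose $n\geq1$ and $\omega_1,\dots,\omega_r\in\Lambda$ with $\langle\omega_i,\alpha_j^\vee\rangle=n\delta_{ij}$. If the derived group is simply connected we may take $n=1$. We claim that the map
\[
\mathsf S_g\to\{0,1,\dots,2n\}^r,\qquad\mu\mapsto\bigl(\min\{\langle\mu,\alpha_i^\vee\rangle,2n\}\bigr)_{i}
\]
is injective.

Suppose that $\mu$ and $\mu'$ have the same image, and let $J$ be the set of indices where the entry is less than $2n$. In the definition of $\mathsf S_g$ we may take $\omega$ to be any character of $G$, or any $\omega_i$ with $i\notin J$. So $\mu-\mu'$ is orthogonal to all of these, and therefore lies in the span of the $\alpha_j$ with $j\in J$. It is also orthogonal to these roots, by the definition of $J$. Hence $\mu=\mu'$, and $|\mathsf S_g|\leq(2n+1)^r$. \qed

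\begin{remark}
Theorem~\ref{thm:skein} implies that the identity of every object of $\SkCat_G(\Sigma)$ is a finite sum of morphisms factoring through the $\Dist_{V_\mu}$ with $\mu\in\mathsf S_g$. In this form it passes to disconnected closed surfaces, using one point on each component. It also shows that, if $\Sigma$ is embedded in the interior of an oriented $3$-manifold, then the skein module of that manifold is spanned by ribbon graphs crossing $\Sigma$ in a single strand, coloured by an element of $\mathsf S_g$.
\end{remark}

\end{document}
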